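\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\mm}{{\mathbf m}}
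\newcommand{\rd}{{\rm d}}
\newcommand{\wt}{\widetilde}

\title[Finite determination for free families]{An effective answer to the Nirenberg--Spencer question for families of holomorphic embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hwang asked whether the infinitesimal neighborhoods of some finite order of the members of a free family of compact submanifolds determine their germs. He proved that they do, with a non-effective order, when the sections of the normal bundle separate points. We answer the question for every free family. The order is explicit and depends only on the codimension $q$ and on the dimension $h$ of a space of vector fields along a member. It is a polynomial of degree $q+1$ in $h$, and examples show that this degree is optimal. For free rational curves of anti-canonical degree $d$ in dimension $n\geq 3$, the optimal order grows like $d^{n-1}$. As an application, we prove the formal principle for general members of any free family, and hence Hirschowitz's conjecture for all globally generated vector bundles.
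\end{abstract}

\maketitle

\noindent {\sc Keywords.} infinitesimal neighborhood, free submanifold, multiplicity estimate, formal principle

\noindent {\sc MSC2020 Classification.} 32C22, 32G10, 58A15

\section{Introduction}

All spaces and maps are complex-analytic and manifolds are second countable. Compact submanifolds are assumed to be connected, of positive dimension and of positive codimension. For a submanifold $A\subset X$ with ideal $\sI_A$ and normal bundle $N_{A/X}$, we write $(A/X)_\ell$ for the subspace defined by $\sI_A^{\ell+1}$, $(A/X)_\infty$ for the formal neighborhood, and $(A/X)_\sO$ for the germ of $X$ along $A$. The maximal ideal at a point $x$ is $\mm_x$.

Nirenberg and Spencer \cite{NS} asked whether $(A/X)_\sO$ can be recovered from $(A/X)_\ell$ for some finite $\ell$ when $N_{A/X}$ is positive. Under strong positivity assumptions it can (see \cite{Gr66}). Hwang \cite{Hw21} showed that this fails for free rational curves, and proposed to use the neighborhoods of all deformations of $A$ at once. We adopt his terminology.

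\begin{definition}\label{d.iso}
A {\em free family} in a complex manifold $X$ is a connected nonsingular open subset $\sK$ of the Douady space of $X$ whose points $t$ correspond to submanifolds $A_t\subset X$ with globally generated normal bundles. Let $\sU\subset\sK\times X$ be the universal family. The projections $\rho:\sU\to\sK$ and $\mu:\sU\to X$ are submersions. Put $\sU_\ell=(\sU/\sK\times X)_\ell$. This space is proper and flat over $\sK$, with fibers $(A_t/X)_\ell$. Let $\wt\sK$ be a free family in $\wt X$.
\begin{itemize}
\item[(1)] $\sK$ and $\wt\sK$ are {\em iso-equivalent up to order $\ell$} if some biholomorphic map $f:W\to\wt W$ between nonempty open subsets of $\sK$ and $\wt\sK$ lifts to an isomorphism $\sU_\ell|_W\cong\wt\sU_\ell|_{\wt W}$.
\item[(2)] They are {\em germ-equivalent} if $(A/X)_\sO\cong(\wt A/\wt X)_\sO$ for some member $A$ of $\sK$ and some member $\wt A$ of $\wt\sK$.
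\item[(3)] Let $\ell(\sK)\leq\infty$ be the least $\ell\geq1$ such that every free family iso-equivalent to $\sK$ up to order $\ell$ is germ-equivalent to $\sK$.
\end{itemize}
\end{definition}

The following is Question 1.5 of \cite{Hw21}, in the form given in Remark 2.3 there. (We use the numbering of the arXiv version.)

\begin{question}\label{q.family}
Is $\ell(\sK)$ finite for every free family $\sK$?
\end{question}

Theorem 1.7 of \cite{Hw21} gives a positive answer when the normal bundle of a general member is {\em separating}, meaning that the subspaces $H^0(A,N_{A/X}\otimes\mm_x)$, $x\in A$, are pairwise distinct. Its proof rests on Morimoto's version \cite{Mor} of Cartan's equivalence method and yields no bound for $\ell(\sK)$. Remark 7.5 of \cite{Hw21} asks whether there is a bound in terms of $\dim\sU$ in this case. Theorem 1.6 of \cite{Hw21} asserts that $\ell(\sK)=1$ when $H^0(A,T_A)=0$. That statement needs a further hypothesis: Example \ref{e.genus2} below shows that $\ell(\sK)$ is unbounded for curves of genus two.

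We answer Question \ref{q.family} in general and effectively. Let $h(\sK)$ be the dimension, for general $t\in\sK$, of
$$\sH_t:={\rm Im}\big(H^0((A_t/X)_1,T_X)\to H^0(A_t,T_X|_{A_t})\big).$$
Note that $h(\sK)\leq h^0(A_t,T_{A_t})+\dim\sK$.

\begin{theorem}\label{t.main}
Let $\sK$ be a free family of submanifolds of codimension $q$ in $X$, and let $h\geq h(\sK)$ be a positive integer. Put
$$\ell=h\binom{qh}{q}+(q+2)(qh+2).$$
Then $\ell(\sK)\leq\ell$. More precisely, there is a dense open subset $\sK^o\subset\sK$ such that the following holds for every free family $\wt\sK$ in a manifold $\wt X$ and every biholomorphic map $f:W\to\wt W$ between open subsets of $\sK$ and $\wt\sK$.
\begin{itemize}
\item[(1)] If $f$ lifts to an isomorphism $F:\sU_\ell|_W\to\wt\sU_\ell|_{\wt W}$, then for every $t\in W\cap\sK^o$ there is an isomorphism $(A_t/X)_\sO\cong(\wt A_{f(t)}/\wt X)_\sO$ which agrees with $F$ on $(A_t/X)_1$.
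\item[(2)] If $(A_t/X)_\ell\cong(\wt A_{f(t)}/\wt X)_\ell$ for each $t\in W$, with no assumption on how the isomorphisms depend on $t$, then $(A_t/X)_\sO\cong(\wt A_{f(t)}/\wt X)_\sO$ for all $t$ in a dense open subset of $W$.
\end{itemize}
\end{theorem}

Since $q\leq\dim\sK$, the next statement settles the question on $\ell(\sK)$ in Remark 7.5 of \cite{Hw21}.

\begin{corollary}\label{c.sep}
Let $r=\dim\sK$. If a general member of $\sK$ has separating normal bundle, or has no nonzero vector field, then Theorem \ref{t.main} applies with $h=r^2+r$. So $\ell(\sK)$ is bounded in terms of $r$ alone.
\end{corollary}

For general minimal rational curves on an $n$-dimensional manifold one can take $h=2n+1$. Thus the order needed to conclude $X\cong\wt X$ in the Cartan--Fubini type theorem \cite[Theorem 1.8]{Hw21} is bounded explicitly in terms of $n$.

For fixed $q$, the bound in Theorem \ref{t.main} is a polynomial of degree $q+1$ in $h$. This degree cannot be lowered, and we can also determine the order of growth for rational curves.

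\begin{theorem}\label{t.sharp}
\begin{itemize}
\item[(1)] For $q\geq1$ and $h\geq q+7$, there is a free family $\sK$ of surfaces of codimension $q$ with $\dim\sK=q+1$, $h(\sK)\leq h$ and $\ell(\sK)\geq\binom{h-4}{q+1}$.
\item[(2)] For $n\geq3$ and $d\geq6$, let $\ell(n,d)$ be the supremum of $\ell(\sK)$ over the free families of rational curves of anti-canonical degree $d$ in manifolds of dimension $n$. With $k=(n-1)d$,
$$\binom{n+d-3}{n-1}\leq\ell(n,d)\leq3(n+d)\binom{k+n-2}{n-2}+(n+1)(k+2)+1.$$
Both bounds are polynomials of degree $n-1$ in $d$.
\end{itemize}
\end{theorem}

By (1), no bound in terms of $\dim\sU$ holds for all free families.

Our method also applies to formal neighborhoods. Following \cite{Hw19}, we say that $A\subset X$ satisfies the {\em formal principle} if, for every isomorphism $(A/X)_\infty\to(\wt A/\wt X)_\infty$ and every $p\geq1$, some isomorphism $(A/X)_\sO\to(\wt A/\wt X)_\sO$ agrees with it on $(A/X)_p$. A conjecture of Hirschowitz \cite{Hir} predicts this for every member of a free family.

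\begin{theorem}\label{t.formal}
Let $\sK$ be any free family. Then $A_t\subset X$ satisfies the formal principle for all $t$ in a dense open subset of $\sK$. In particular, the zero section of any globally generated vector bundle on a compact complex manifold satisfies the formal principle.
\end{theorem}

The first assertion was proved in \cite[Theorem 1.5]{Hw19} for separating normal bundles. The second is Conjecture 1.4 of \cite{Hw19}, proved there for separating bundles and for bundles on Fano manifolds. Hong and Hwang \cite{HH} obtained the stronger property of convergence for general members of bracket-generating families satisfying two immersion conditions. We make no claim about Hirschowitz's conjecture for special members.

The idea of the proof is to make the problem linear. The derivative of a family of isomorphisms of order $\ell$ with respect to the parameter is a vector field on $(A_t/X)_{\ell-1}$. We show that such a vector field is approximated by a genuine vector field near $A_t$. The flows of these vector fields allow us to correct the family until it comes from a single map. The Frobenius theorem suffices for this step.

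Several ingredients have classical models. Propagating multiplicities along chains of members is an idea from the proof of the boundedness of Fano manifolds \cite{Na}. Lemma \ref{l.chain} is a quantitative analog of the Segre set criterion of Baouendi, Ebenfelt and Rothschild \cite{BER}. Section \ref{s.vf} combines Spencer's operator \cite{Sp} with a stabilization argument in the manner of Singer \cite{Si}. The double fibration of $\sU$ is the structure used in \cite{Hw19, Hw21, HH}, and our examples are modeled on the blowups in \cite[Section 5]{Hw21}.

\medskip
Section \ref{s.prelim} attaches a foliation and a vector bundle to a free family. Section \ref{s.mult} contains the multiplicity estimate, from which Section \ref{s.vf} derives the approximation of vector fields. The biholomorphic maps are constructed in Section \ref{s.map}. Section \ref{s.proof} deduces Theorem \ref{t.main}, Corollary \ref{c.sep} and Theorem \ref{t.formal}. The examples are in Section \ref{s.ex}.

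\section{A foliation and a vector bundle associated with a free family}\label{s.prelim}

In Sections \ref{s.prelim}--\ref{s.map} we fix a free family $\sK$ of codimension $q$. Write $U_t=\rho^{-1}(t)\cong A_t$, $T^\rho={\rm Ker}(\rd\rho)$ and $T^\mu={\rm Ker}(\rd\mu)$. We have $T_{\sK,t}=H^0(A_t,N_{A_t/X})$. The tangent space of $\sU$ at $(t,x)$ consists of the pairs $(\zeta,y)\in T_{\sK,t}\oplus T_{X,x}$ such that $y$ represents the normal vector $\zeta(x)$. Hence $T^\rho\oplus T^\mu$ is a subbundle of corank $q$ in $T_\sU$.

\begin{lemma}\label{l.descent}
Let $G$ be a holomorphic map from a neighborhood of $U_t$ in $\sU$ to a manifold, with $\rd G(T^\mu)=0$. Then $G=\Phi\circ\mu$ near $U_t$ for a holomorphic map $\Phi$ defined near $A_t$.
\end{lemma}

\begin{proof}
As $\mu$ is a submersion, for each $x\in A_t$ there is a unique germ $\Phi_x$ at $x$ with $G=\Phi_x\circ\mu$ near $(t,x)$. By uniqueness, these germs form a section over $A_t$ of the sheaf of holomorphic maps on $X$. A section over a compact set extends to a neighborhood.
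\end{proof}

\begin{lemma}\label{l.foliation}
There are a proper analytic subset $\sU^{\rm sing}\subset\sU$ and an integrable subbundle $\sF\subset T_\sK$ over the dense open set $\sK^1=\rho(\sU\setminus\sU^{\rm sing})$ such that
\begin{itemize}
\item[(i)] outside $\sU^{\rm sing}$, the brackets of length at most $q+1$ of local sections of $T^\rho\oplus T^\mu$ span $(\rd\rho)^{-1}(\sF)$; and
\item[(ii)] $\rd\rho(T^\mu)\subset\sF$ at every point of $\rho^{-1}(\sK^1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sE_i\subset T_\sU$ be the coherent subsheaf generated by the brackets of length at most $i$. If $\sE_i$ and $\sE_{i+1}$ have the same generic rank, so do all later terms. Since $\sE_1$ has corank $q$, the generic rank is constant for $i\geq q+1$. Let $\sU^{\rm sing}$ be the set where $T_\sU/\sE_{q+1}$ is not locally free. On its complement, $\sE_{q+1}$ is an integrable subbundle containing $T^\rho$. So the subspace $\rd\rho(\sE_{q+1,u})\subset T_{\sK,t}$ is a locally constant function of $u\in U_t\setminus\sU^{\rm sing}$. This set is connected, and we let $\sF_t$ be the constant value. Then $\sF$ is integrable, (i) holds, and (ii) follows by continuity.
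\end{proof}

Near a point $t_0\in\sK^1$, write $\sF={\rm Ker}(\rd b)$ for a submersion $b:W\to B$. By Lemma \ref{l.descent}, after shrinking $W$ we have $b\circ\rho=\pi\circ\mu$ for a submersion $\pi:\mu(\rho^{-1}(W))\to B$. For $t\in W$, put
$$\sK^t=b^{-1}(b(t)),\qquad\sU^t=\rho^{-1}(\sK^t),\qquad X^t=\pi^{-1}(b(t)).$$
Only the germs of these manifolds along $t$, $U_t$ and $A_t$ matter, and they do not depend on $b$. The map $\mu:\sU^t\to X^t$ is a submersion whose relative tangent bundle is again $T^\mu$. When we restrict a vector field on $X$ to $(A_t/X^t)_i$, we restrict it as a section of $T_X$. It need not be tangent to $X^t$.

By Grauert's theorem \cite[Chapter III]{BS}, over the dense open set where $h^0((A_t/X)_i,T_X)$ is minimal for $i=0,1$, these spaces are the fibers of vector bundles $\sR_0$ and $\sR_1$ whose formation commutes with base change. Let $\sK'\subset\sK^1$ be the dense open subset where this holds and where $\sR_1\to\sR_0$ has maximal rank. Its image $\sH$ is a vector bundle of rank $h(\sK)$ on $\sK'$, with fibers $\sH_t$.

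A local section $\sigma$ of $\sH$, on $\sK'$ or on $\sK^t$, gives a section $\sigma^\sU$ of $\mu^*T_X$ over the corresponding part of $\sU$. Sections of $\mu^*T_X$ can be differentiated along the fibers of $\mu$, and we denote this derivative by $\rd_\mu$. By Lemma \ref{l.descent}, a section $\sigma$ on a neighborhood of $t$ in $\sK'$ with $\rd_\mu\sigma^\sU=0$ comes from a vector field near $A_t$.

\begin{lemma}\label{l.jet}
Let $t\in\sK'$ and $v\in H^0((A_t/X)_{j+1},T_X)$. There is a section $\sigma$ of $\sH$ near $t$ with $\sigma^\sU\equiv\mu^*v$ modulo $\mm_t^{j+1}$. Moreover, $\rd_\mu\sigma^\sU$ vanishes to order at least $j$ along $U_t$.
\end{lemma}

\begin{proof}
On $\sK\times X$ we have $\sI_{A_t}\subset\sI_\sU+\mm_t$, and therefore
\begin{equation}\label{e.ideals}
\sI_{A_t}^{i+j+1}\subset\sI_\sU^{i+1}+\mm_t^{j+1}.
\end{equation}
Taking $i=1$, we see that $v$ gives a section of $T_X$ on $\sU_1\times_\sK(t/\sK)_j$. By base change it is the restriction of a section of $\sR_1$ near $t$. Let $\sigma$ be the image of this section. The last assertion holds because $\rd_\mu$ annihilates the pullback of a local representative of $v$.
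\end{proof}

\begin{definition}\label{d.delta}
An integer $\delta\geq0$ is {\em admissible} if, for each $t\in\sK'$ and all $x$ in a dense open subset of $A_t$, no nonzero element of $\sH_t$ has vanishing $\delta$-jet at $x$.
\end{definition}

\begin{lemma}\label{l.delta}
If $h\geq h(\sK)$ is a positive integer, then $h-1$ is admissible.
\end{lemma}

\begin{proof}
Let $Q_i(x)\subset\sH_t$ be the space of sections with vanishing $i$-jet at $x$, and let $Q_{-1}=\sH_t$. On a connected dense open subset of $A_t$, the $Q_i$ with $i<h$ are subbundles of the trivial bundle with fiber $\sH_t$. Derivatives of local sections of $Q_{i+1}$ lie in $Q_i$. So if $Q_i=Q_{i+1}$, this subspace is independent of $x$. Its elements then vanish on an open set, and it is zero. Thus the ranks decrease strictly until they reach zero, which gives $Q_{h-1}=0$.
\end{proof}

\section{A multiplicity estimate}\label{s.mult}

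An {\em arc} in a germ $(Z,u)$ is a holomorphic map $\gamma:(\C,0)\to(Z,u)$.

\begin{lemma}\label{l.chain}
Let $(Z,u)$ be a germ of manifold with two submersions $\mu$ and $\rho$. Assume that $T^\mu\cap T^\rho=0$, that $T^\mu\oplus T^\rho$ has corank at most $q$, and that the brackets of length at most $q+1$ of its sections span $T_{Z,u}$. Let $g\in\sO_{Z,u}$ have multiplicity $m<\infty$. Then there are arcs $\gamma_0,\ldots,\gamma_{q+2}$, with $\gamma_0$ constant, such that
$$\mu\circ\gamma_i=\mu\circ\gamma_{i-1}\ \ (i\mbox{ odd}),\qquad\rho\circ\gamma_i=\rho\circ\gamma_{i-1}\ \ (i\mbox{ even}),$$
and ${\rm ord}(g\circ\gamma_{q+2})\leq(q+1)m$.
\end{lemma}

\begin{proof}
Choose a frame of commuting vector fields for $T^\mu$, and another for $T^\rho$. Let $\fa_i$ be the $\C$-span of the first frame for odd $i$, and of the second for even $i$. For $g'\in\sO_{Z,u}$, let $\nu(g')$ be the least $a\geq0$ such that $(Y_1\cdots Y_ag')(u)\neq0$ for some $Y_1,\ldots,Y_a\in\fa_1\cup\fa_2$. There is a frame of $T_Z$ made of brackets of length at most $q+1$ of elements of $\fa_1\cup\fa_2$. Some product of $m$ members of this frame, applied to $g$, is nonzero at $u$. Hence $\nu(g)\leq(q+1)m$.

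By the Leibniz rule, the sets $I^a=\{\nu\geq a\}$ form a multiplicative filtration by ideals, and $\mm_u^a\subset I^a$. Let $R=\bigoplus_aI^a/I^{a+1}$, and let $o:R\to\C$ be the projection to degree zero. Put $n=\dim Z$. The part of $R$ of degree at most $a$ has dimension at most $\binom{a+n}{n}$. So any $n+1$ elements of $R$ are algebraically dependent.

Each $Y\in\fa_1\cup\fa_2$ induces a derivation of $R$ of degree $-1$, and hence an automorphism $e^Y$. For $P\in R$, define a polynomial $E_i(P)$ on $\fa_1\times\cdots\times\fa_i$ by
$$E_i(P)(Y_1,\ldots,Y_i)=o(e^{Y_1}\cdots e^{Y_i}P).$$
Each $E_i$ is a ring homomorphism to a domain. The kernels form a chain of prime ideals ${\rm Ker}(o)\supset\fp_1\supset\fp_2\supset\cdots$. As $\fa_i$ is commutative, $\fp_i$ is stable under $e^Y$ for all $Y\in\fa_i$, and therefore under all $Y\in\fa_i$.

Suppose that $\fp_i=\fp_{i+1}$. This ideal is then stable under $\fa_1\cup\fa_2$. So each of its elements $P$ satisfies $o(Y_1\cdots Y_aP)=0$ for all words $Y_1\cdots Y_a$. By the definition of $\nu$, every homogeneous component of $P$ vanishes. Thus the chain decreases strictly until it reaches zero.

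At each strict step the transcendence degree of $R/\fp_i$ increases, and it never exceeds $n$. The image of $E_2$ contains all linear forms on $\fa_1\times\fa_2$, because $T^\mu\cap T^\rho=0$. So $R/\fp_2$ has transcendence degree at least $n-q$. There are therefore at most $q$ strict steps after $\fp_2$, and $\fp_{q+2}=0$.

Let $P\neq0$ be the class of $g$ in degree $\nu(g)$. Choose $Y_i\in\fa_i$ with $E_{q+2}(P)(Y_1,\ldots,Y_{q+2})\neq0$, and set $\gamma_i(\varepsilon)=\exp(\varepsilon Y_i)(\gamma_{i-1}(\varepsilon))$. The Taylor series of $g\circ\gamma_{q+2}$ is $(e^{\varepsilon Y_1}\cdots e^{\varepsilon Y_{q+2}}g)(u)$. Its coefficient of $\varepsilon^{\nu(g)}$ is $E_{q+2}(P)(Y_1,\ldots,Y_{q+2})\neq0$.
\end{proof}

\begin{proposition}\label{p.mult}
Let $\delta$ be admissible and let $t\in\sK'$. Let $\sigma$ be a germ of section of $\sH$ on $\sK^t$ which vanishes at $t$ to finite order $m>q\delta$. Then the order of vanishing of $\rd_\mu\sigma^\sU$ along $U_t\subset\sU^t$ is less than $(q+2)m-1$.
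\end{proposition}

\begin{proof}
Assume the contrary. Write $\sigma=\sum c_ae_a$ in a frame of $\sH$. Choose $u=(t,x)\in U_t\setminus\sU^{\rm sing}$ so general that $x$ is as in Definition \ref{d.delta} and $\sigma^\sU$ has multiplicity exactly $m$ at $u$. By Lemma \ref{l.foliation}, the germ $Z=(\sU^t,u)$ satisfies the assumptions of Lemma \ref{l.chain}. Trivialize $T_X$ near $x$, so that $\sigma^\sU$ becomes a vector-valued function $s$ on $Z$.

We record two properties of $s$. First, in coordinates adapted to $\mu$ our assumption gives
\begin{equation}\label{e.split}
s=s_0\circ\mu+s_1,\qquad s_1\in\mm_u^{(q+2)m}.
\end{equation}
Second, the $\delta$-jets of the $e_a^\sU$ along the fibers of $\rho$ are linearly independent near $u$. Their matrix has a holomorphic left inverse. So there are differential operators $L_a$ of order at most $\delta$ on $Z$ with
\begin{equation}\label{e.coeff}
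c_a\circ\rho=L_as,\qquad s=\sum(c_a\circ\rho)\,e_a^\sU.
\end{equation}

For an arc $\gamma$, let $J^i_\gamma$ be the ideal of all $g\in\sO_{Z,u}$ such that
$${\rm ord}\big((Lg)\circ\gamma\big)>(q+1)m$$
for every differential operator $L$ of order less than $i$. We apply this notation to vector-valued functions componentwise. If $g$ is a pullback by $\mu$ (resp.\ by $\rho$), then whether $g\in J^i_\gamma$ depends only on $\mu\circ\gamma$ (resp.\ on $\rho\circ\gamma$). Also $s_1\in J^m_\gamma$ for every $\gamma$. Suppose now that $s\in J^i_\gamma$ with $i\leq m$, and let $\gamma'$ be another arc.
\begin{itemize}
\item If $\mu\circ\gamma'=\mu\circ\gamma$, then $s\in J^i_{\gamma'}$ by (\ref{e.split}).
\item If $\rho\circ\gamma'=\rho\circ\gamma$, then (\ref{e.coeff}) gives $c_a\circ\rho\in J^{i-\delta}_\gamma$. Hence $c_a\circ\rho\in J^{i-\delta}_{\gamma'}$, and $s\in J^{i-\delta}_{\gamma'}$.
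\end{itemize}

Apply Lemma \ref{l.chain} to a component $g$ of $s$ of multiplicity $m$. As $\gamma_0$ is constant, $s\in J^m_{\gamma_0}$. The chain has $\lfloor q/2\rfloor+1\leq q$ steps of the second kind. So $s\in J^{m-q\delta}_{\gamma_{q+2}}\subset J^1_{\gamma_{q+2}}$. This gives ${\rm ord}(g\circ\gamma_{q+2})>(q+1)m$, a contradiction.
\end{proof}

\section{Approximation of vector fields on infinitesimal neighborhoods}\label{s.vf}

\begin{definition}\label{d.S}
Let $J^j\sH$ be the vector bundle on $\sK'$ whose fiber at $t$ consists of the $j$-jets at $t$ of sections of $\sH|_{\sK^t}$. Let $S_j(t)$ be the subspace of jets of those $\sigma$ for which $\rd_\mu\sigma^\sU$ vanishes to order at least $j$ along $U_t$. This condition depends only on the $j$-jet. For $i\leq j$, let $S_{i,j}(t)\subset S_i(t)$ be the image of $S_j(t)$ under truncation.
\end{definition}

\begin{lemma}\label{l.dim}
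Let $t\in\sK'$ and $N'=N_{A_t/X^t}$. For every $k\geq0$,
$$\dim S_k(t)\leq\sum_{i=0}^kh^0(A_t,{\rm Sym}^iN'^*\otimes T_X)\quad\mbox{and}\quad\dim S_k(t)\leq h(\sK)\binom{k+q}{q}.$$
\end{lemma}

\begin{proof}
Filter $S_k(t)$ by the order of vanishing at $t$. The leading term of an element of order $i\leq k$ is a homogeneous polynomial map $P:\sF_t\to\sH_t$ of degree $i$. For $x\in A_t$, the evaluation $\sF_t\to N'_x$ is surjective with kernel $\rd\rho(T^\mu_{(t,x)})$. The vanishing of the terms of degree $i-1$ in $\rd_\mu\sigma^\sU$ says that $\zeta\mapsto P(\zeta)(x)$ has zero derivative in the directions of this kernel. So $P(\zeta)(x)$ depends only on $\zeta(x)\in N'_x$. Thus $P$ is a section of ${\rm Sym}^iN'^*\otimes T_X$, which gives the first inequality.

Choose a subspace $Q\subset\sF_t$ of dimension at most $q$ which maps onto $N'_x$ for general $x$. Then $P$ is determined by $P|_Q\in{\rm Sym}^iQ^*\otimes\sH_t$. Summing over $i$ gives the second inequality.
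\end{proof}

Fix an admissible $\delta$ and put $k=q\delta$. Choose an integer $s_o$ with $\dim S_k(t)\leq s_o$ for all $t\in\sK'$, and set
\begin{equation}\label{e.ell}
\ell_o=s_o+(q+2)(k+2)+1.
\end{equation}

\begin{theorem}\label{t.vf}
There is a dense open subset $\sK^o\subset\sK'$ with the following property. For each $t_0\in\sK^o$ there is a finite-dimensional space $V$ of vector fields on a neighborhood of $A_{t_0}$ in $X$ such that, for all $t$ near $t_0$,
\begin{itemize}
\item[(i)] each element of $H^0((A_t/X)_{\ell_o-1},T_X)$ agrees on $(A_t/X^t)_{k+1}$ with an element of $V$; and
\item[(ii)] an element of $V$ which vanishes on $(A_t/X^t)_k$ is zero.
\end{itemize}
\end{theorem}

\begin{proof}
As $U_t$ is connected, the condition defining $S_j(t)$ can be tested in one coordinate chart of $\sU$. So $S_j$ is locally the common kernel of a collection of holomorphic linear forms on $J^j\sH$. Hence there is a dense open set $\sK^o\subset\sK'$ on which, for all $i\leq j\leq\ell_o$, the $S_j$ are subbundles and the truncations $S_j\to S_i$ have locally constant rank. We work near a point $t_0\in\sK^o$.

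Put $j_0=(q+2)(k+2)-1$ and let $j\geq j_0$. By Proposition \ref{p.mult}, no element of $S_j(t)$ has order exactly $k+1$ or $k+2$. So the truncations
\begin{equation}\label{e.trunc}
S_{k+2,j}\to S_{k+1,j}\to S_{k,j}
\end{equation}
are isomorphisms. The bundles $S_{k,j}$ decrease with $j$ and have rank at most $s_o$. We can therefore fix $j$ with $j_0\leq j\leq j_0+s_o=\ell_o-2$ and $S_{k,j}=S_{k,j+1}$. Applying (\ref{e.trunc}) to $j$ and to $j+1$, we obtain
$$E_i:=S_{i,j}=S_{i,j+1}\quad\mbox{for }i=k,k+1,k+2,\qquad E_{k+2}\cong E_{k+1}\cong E_k.$$

Take coordinates $(w,b)$ on $\sK$ and a frame of $\sH$. A section of $J^{i+1}\sH$ is represented by a vector-valued function $\sigma(w,b;w')$ modulo $(w'-w)^{i+2}$. Here $(w,b)$ is the base point and $w'$ is the variable on its leaf. Differentiating with respect to $w_a$, with $w'$ fixed, defines the Spencer operator $D_a:J^{i+1}\sH\to J^i\sH$. These operators commute with one another and with truncation, and they satisfy the Leibniz rule. A section killed by all $D_a$ is the jet of a section of $\sH$.

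The operator $\rd_\mu$ acts on $w'$ and on the fiber coordinates of $\rho$, and its coefficients do not involve $w$. It therefore commutes with $\partial/\partial w_a$. Since $\partial/\partial w_a$ lowers the order in $w'-w$ by at most one, $D_a$ sends sections of $S_{j+1}$ to sections of $S_j$. For $i=k,k+1$, local sections of $E_{i+1}$ lift to $S_{j+1}$. Hence $D_a$ sends them to sections of $S_{i,j}=E_i$.

Composing $D_a$ with $E_k\cong E_{k+1}$, we get a connection $\nabla$ on $E_k$ along the leaves of $\sF$. If $\sigma\in E_{k+2}$ lifts $\bar\sigma\in E_k$, then $D_a\sigma\in E_{k+1}$ lifts $\nabla_a\bar\sigma$. So $\nabla_c\nabla_a\bar\sigma=D_cD_a\sigma$ is symmetric in $a$ and $c$, that is, $\nabla$ is flat. By the Frobenius theorem with the parameter $b$, the bundle $E_k$ has a horizontal holomorphic frame near $t_0$.

The lift of this frame to $E_{k+1}$ is killed by all $D_a$. It therefore consists of the $(k+1)$-jets of sections $\sigma_1,\ldots,\sigma_e$ of $\sH$, defined on a neighborhood of $t_0$ in $\sK$. Their $1$-jets lie in $S_1$ at every point, so $\rd_\mu\sigma_a^\sU=0$. By Lemma \ref{l.descent}, $\sigma_a^\sU=\mu^*v_a$ for vector fields $v_a$ near $A_{t_0}$. Let $V$ be their span.

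Since $\mu:\sU^t\to X^t$ is a submersion, the order of a section of $T_X|_{X^t}$ along $A_t$ equals the order of its pullback along $U_t$. The $k$-jets of the $\sigma_a$ form a basis of $E_k(t)$, which proves (ii). For (i), note that $\ell_o-1\geq j+1$. By Lemma \ref{l.jet}, a section on $(A_t/X)_{\ell_o-1}$ gives an element of $S_j(t)$. Its $(k+1)$-jet lies in $E_{k+1}(t)$, which is spanned by the jets of the $\sigma_a$.
\end{proof}

\section{Construction of biholomorphic maps}\label{s.map}

We keep $k$, $\ell_o$ and $\sK^o$ from Section \ref{s.vf}. The next theorem does not require a family to be given on $\wt X$.

\begin{theorem}\label{t.map}
Let $t_0\in\sK^o$, $A=A_{t_0}$ and $\ell\geq\ell_o$. Let $W$ be a neighborhood of $t_0$ and let $\varphi:\sU_\ell|_W\to\wt X$ be a holomorphic map to a manifold. Write $\varphi_t$ for its restriction to $(A_t/X)_\ell$. Assume that
\begin{itemize}
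\item[(a)] $\varphi_{t_0}$ is an isomorphism onto $(\wt A/\wt X)_\ell$ for a submanifold $\wt A\subset\wt X$; and
\item[(b)] the characteristic map $\kappa:T_{\sK,t_0}\to H^0(\wt A,N_{\wt A/\wt X})$ of the family of submanifolds $\varphi_t(A_t)$ is injective.
\end{itemize}
Then there is an isomorphism $\Phi:(A/X)_\sO\to(\wt A/\wt X)_\sO$ which agrees with $\varphi_{t_0}$ on $(A/X)_1$.

Suppose in addition that, for some $p\geq1$, the restriction of $\varphi$ to $\sU_\ell\times_\sK(t_0/\sK)_p$ is the projection to $X$ followed by an isomorphism $\widehat\varphi:(A/X)_\infty\to(\wt A/\wt X)_\infty$. Then $\Phi$ can be chosen to agree with $\widehat\varphi$ on $(A/X)_p$.
\end{theorem}

\begin{proof}
{\em Step 1. A $V$-valued form.} Let $V$ be as in Theorem \ref{t.vf}. For small $v\in V$, let $g_v$ be the time-one flow of $v$, defined on a fixed neighborhood of $A$. Let $M$ be a small neighborhood of $z_0=(t_0,0)$ in $W\times V$. As $\sK$ is open in the Douady space, there is a holomorphic map $\tau:M\to\sK$ with
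$$A_{\tau(t,v)}=g_v^{-1}(A_t),\qquad\tau(t,0)=t.$$
Let $\sU_M\subset M\times X$ be the pullback of $\sU$ by $\tau$, and let $\sI$ be its ideal.

Near each point of $U_{t_0}$, extend $\varphi$ to a holomorphic map on an open subset of $\sK\times X$. For $z=(t,v)$, put $\psi(z,x)=\varphi(t,g_v(x))$. These local maps agree modulo $\sI^{\ell+1}$. By (a), the partial differential $\partial_x\psi$ is invertible. For a vector field $\xi$ on $M$, define
$$\theta(\xi)=(\partial_x\psi)^{-1}(\xi\psi).$$
This is a local vector field on $X$ depending on $z$, and it is well defined modulo $\sI^\ell$. By definition,
\begin{equation}\label{e.dpsi}
\rd\psi(\xi,y)=\partial_x\psi\,(y+\theta(\xi))\qquad\mbox{for }y\in T_X.
\end{equation}
So $\xi-\theta(\xi)$ is the unique lift of $\xi$ to $M\times X$ which annihilates $\psi$. The bracket of two such lifts is again such a lift. This gives, for each local extension,
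\begin{equation}\label{e.MC}
\theta([\xi,\eta])=\xi\theta(\eta)-\eta\theta(\xi)-[\theta(\xi),\theta(\eta)].
\end{equation}

For $\xi\in T_{M,z}$ we have $\theta(\xi)\in H^0((A_{\tau(z)}/X)_{\ell-1},T_X)$. By Theorem \ref{t.vf}, there is a unique $\omega(\xi)\in V$ with
$$\omega(\xi)=\theta(\xi)\quad\mbox{on }(A_{\tau(z)}/X^{\tau(z)})_{k+1}.$$
The $V$-valued $1$-form $\omega$ is holomorphic. Indeed, by Theorem \ref{t.vf}(ii) there are finitely many local sections $x_i(z)$ of $\sU_M\to M$ such that an element of $V$ is determined by its $(k+1)$-jets along $X^{\tau(z)}$ at the points $x_i(z)$. Then $\omega(\xi)$ is obtained by applying a holomorphic matrix to the corresponding jets of $\theta(\xi)$.

\smallskip
{\em Step 2. The kernel of $\omega$.} At $z_0$ we have $\theta(0,v)=v$, so $\omega(0,v)=v$. After shrinking $M$, the kernel $\sD$ of $\omega$ is therefore a subbundle, and $\sD_{z_0}$ projects isomorphically to $T_{\sK,t_0}$.

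Let $\xi=(\zeta,v)\in\sD_{z_0}$. The submanifold $\psi(z,A_{\tau(z)})=\varphi_t(A_t)$ depends only on $t$, so its infinitesimal deformation in the direction $\xi$ is $\kappa(\zeta)$. Since $\theta(\xi)$ vanishes on $A$, formula (\ref{e.dpsi}) shows that this deformation is also the image of $\rd\tau(\xi)\in H^0(A,N_{A/X})$ under $\rd\varphi_{t_0}$. By (b), $\rd\tau$ is injective on $\sD_{z_0}$. Shrinking $M$ again, we get an isomorphism $\rd\tau:\sD\to\tau^*T_\sK$. Let
$$\sD'=\sD\cap{\rm Ker}\,\rd(b\circ\tau)$$
be the subbundle corresponding to $\tau^*\sF$.

\smallskip
{\em Step 3. $\sD'$ is integrable.} Consider the submanifold
$$\sX=\{(z,x):\pi(x)=b(\tau(z))\}\subset M\times X.$$
It contains $\sU_M$, and its fiber over $z$ is $X^{\tau(z)}$. Let $\xi,\eta$ be sections of $\sD'$. Regarded as vector fields on $M\times X$, they are tangent to $\sX$. The restrictions of $\theta(\xi)$ and $\theta(\eta)$ to $\sX$ vanish to order at least $k+2$ along $\sU_M$. Hence, on $\sX$, the first two terms on the right of (\ref{e.MC}) vanish to order at least $k+1$ along $\sU_M$. So does the third, because each of its summands contains an undifferentiated component of $\theta(\xi)$ or of $\theta(\eta)$.

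Thus $\theta([\xi,\eta])$ vanishes on $(A_{\tau(z)}/X^{\tau(z)})_k$ for every $z$. Theorem \ref{t.vf}(ii) gives $\omega([\xi,\eta])=0$. As $[\xi,\eta]$ is tangent to the fibers of $b\circ\tau$, it is a section of $\sD'$.

\smallskip
{\em Step 4. The map $\Phi$.} Choose a germ of submanifold $\Sigma_0\subset M$ at $z_0$ with $\sD_{z_0}=T_{\Sigma_0,z_0}\oplus\sD'_{z_0}$. The local leaves of $\sD'$ through $\Sigma_0$ form a germ of submanifold $\Sigma$ with $T_{\Sigma,z_0}=\sD_{z_0}$. By Step 2, $\tau|_\Sigma$ has a local inverse $\lambda:(\sK,t_0)\to\Sigma$, and $\rd\lambda(\sF)=\sD'|_\Sigma$. For $(t,x)\in\sU$ with $t$ near $t_0$, the point $(\lambda(t),x)$ lies in $\sU_M$. So
$$G(t,x)=\psi(\lambda(t),x)$$
does not depend on the local extensions. By (\ref{e.dpsi}),
$$\rd G(\zeta,y)=\partial_x\psi\,\big(y+\theta(\rd\lambda(\zeta))\big).$$
A vector in $T^\mu$ has the form $(\zeta,0)$ with $\zeta\in\sF$. Then $\rd\lambda(\zeta)\in\sD$, so $\theta(\rd\lambda(\zeta))$ vanishes on $A_t$, and $\rd G(\zeta,0)=0$. By Lemma \ref{l.descent}, $G=\Phi\circ\mu$ for a holomorphic map $\Phi$ defined near $A$.

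At $t_0$ we have $\rd\lambda(\zeta)\in\sD$ for every $\zeta$, so $\rd G=\rd\varphi_{t_0}\circ\rd\mu$ along $U_{t_0}$. Hence $\Phi$ and $\varphi_{t_0}$ have the same values and the same differentials along $A$. In other words, they agree on $(A/X)_1$. In particular $\Phi$ is injective on the compact set $A$ and locally biholomorphic along it. So it is an isomorphism of germs.

\smallskip
{\em Step 5. Approximation.} Make the additional assumption, and write $\mm=\mm_{t_0}$. Locally,
$$\varphi(t,x)\equiv\chi(x)\mod\sI_\sU^{\ell+1}+\mm^{p+1},$$
where $\chi$ is a holomorphic representative of $\widehat\varphi$ on $(A/X)_{\ell+p}$. Differentiating in $t$, we find that $\theta(\zeta,0)\in\sI_\sU^\ell+\mm^p$ over $W\times\{0\}$. Since $\ell>k+1$, the description of $\omega$ in Step 1 shows that its pullback to $W\times\{0\}$ has coefficients in $\mm^p$.

In particular $\sD_{z_0}=T_{\sK,t_0}\times\{0\}$. We may then take $\Sigma_0\subset W\times\{0\}$, and $\Sigma$ is the graph of a map $t\mapsto v(t)$. Write $\omega=\alpha\,\rd t+\beta\,\rd v$, where $\beta$ is invertible and $\alpha$ has entries in $\mm^p+(v)$. For a section $\xi$ of $\sD'|_\Sigma$, the equation $\omega(\xi)=0$ gives $\xi v\in\mm^p+(v(t))$. Suppose that $v(t)\in\mm^i$ with $i\leq p$. Then its derivatives along the leaves of $\sD'|_\Sigma$ lie in $\mm^i$. As $v(t)$ vanishes on the transversal $\Sigma_0$, it lies in $\mm^{i+1}$. By induction, $v(t)\in\mm^{p+1}$.

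It follows that $\lambda(t)\equiv(t,0)$ and $G\equiv\chi\circ\mu$ modulo $\mm^{p+1}$. Since $\mu$ is a submersion, $\Phi$ agrees with $\widehat\varphi$ on $(A/X)_p$.
\end{proof}

\section{Proof of Theorems \ref{t.main} and \ref{t.formal}}\label{s.proof}

We use two standard results.
\begin{itemize}
\item[(A)] Let $Y$ and $Y'$ be second countable complex spaces over a manifold $W$, with $Y\to W$ proper and flat. The functor $T\mapsto{\rm Hom}_T(Y\times_WT,Y'\times_WT)$ is represented by a complex space ${\rm Hom}_W(Y,Y')$, an open subspace of the relative Douady space of $Y\times_WY'$ \cite{Po}. It is second countable by \cite{Fu}. If $Y'\to W$ is also proper and flat, the isomorphisms form an open subspace.
\item[(B)] A formal solution of a system of analytic equations can be approximated to any given order by a convergent solution \cite{Ar}. In particular, this applies to formal sections of a holomorphic map to a manifold.
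\end{itemize}

\begin{proof}[Proof of Theorem \ref{t.main}]
By Lemmas \ref{l.delta} and \ref{l.dim}, we may take $\delta=h-1$, $k=q(h-1)$ and $s_o=h\binom{qh}{q}$. Then (\ref{e.ell}) gives $\ell_o\leq\ell$. Let $\sK^o$ be as in Theorem \ref{t.vf}.

For (1), let $\varphi$ be $F$ followed by the projection to $\wt X$. Then $\varphi_t(A_t)=\wt A_{f(t)}$, so the characteristic map is $\rd f$, which is injective. Theorem \ref{t.map} applies at every point of $W\cap\sK^o$.

For (2), consider the space of isomorphisms in ${\rm Hom}_W(\sU_\ell|_W,f^*\wt\sU_\ell)$. It maps onto $W$ by assumption, and by (A) its reduction is a countable union of locally closed manifolds. By Sard's theorem, over any nonempty open subset of $W$, one of these manifolds has a point at which the projection is a submersion. So holomorphic local sections exist near every point of a dense open subset of $W$. Apply (1) to these sections.
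\end{proof}

\begin{proof}[Proof of Corollary \ref{c.sep}]
Let $A=A_t$ be general and write $N=N_{A/X}$. It suffices to show that the kernel of $\sH_t\to H^0(A,N)$ has dimension at most $r^2$. This kernel consists of vector fields on $A$, so only the separating case needs an argument.

Let $v\in H^0((A/X)_1,T_X)$ be such that $v|_A$ is tangent to $A$. Then $v$ acts on $\sI_A/\sI_A^2$. It thus generates a one-parameter group of automorphisms of $N$ covering the flow $g_\varepsilon$ of $v|_A$. The generator of the induced action on $H^0(A,N)$ depends linearly on $v$. If this generator is zero, then $H^0(A,N\otimes\mm_x)=H^0(A,N\otimes\mm_{g_\varepsilon(x)})$ for all $x$ and $\varepsilon$, and the separating property forces $v|_A=0$. Hence the space of all such $v|_A$ is a subquotient of ${\rm End}\,H^0(A,N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.formal}]
Take $\ell$ and $\sK^o$ as in the proof of Theorem \ref{t.main}. Let $t_0\in\sK^o$, $A=A_{t_0}$ and $p\geq1$, and let $\widehat\varphi:(A/X)_\infty\to(\wt A/\wt X)_\infty$ be an isomorphism. By (\ref{e.ideals}), we have compatible maps
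$$\sU_\ell\times_\sK(t_0/\sK)_j\longrightarrow(A/X)_{\ell+j}\stackrel{\widehat\varphi}{\longrightarrow}\wt X,\qquad j\geq0.$$
They define a formal section of ${\rm Hom}_\sK(\sU_\ell,\sK\times\wt X)\to\sK$ at $t_0$. By (B), some holomorphic section agrees with it on $(t_0/\sK)_p$. The corresponding map $\varphi$ satisfies (a) of Theorem \ref{t.map}. Since $p\geq1$, its characteristic map is the isomorphism $H^0(A,N_{A/X})\to H^0(\wt A,N_{\wt A/\wt X})$ induced by $\widehat\varphi$, so (b) holds too. The last part of Theorem \ref{t.map} gives the formal principle.

If $X$ is the total space of a globally generated vector bundle, the global sections form a free family. Translations by sections are automorphisms of $X$ which act transitively on this family. So the formal principle for one member implies it for the zero section.
\end{proof}

\section{Examples and proof of Theorem \ref{t.sharp}}\label{s.ex}

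Both lower bounds come from an affine line bundle which is trivial to high order along each curve of a family, but is not trivial near any of them.

Fix integers $m,e\geq2$ and put $N=\binom{m+e}{m}$. Consider the curve
$$c(s)=\big(s,s^{e+1},s^{(e+1)^2},\ldots,s^{(e+1)^{m-1}}\big)\in\C^m\subset\BP^m,$$
and let $S$ be the image of a small disc around $s=1$. Choose a line through $c(1)$ which is not tangent to $S$. Let $\beta:Y\to\BP^m$ be the blowup along $S$ of a thin neighborhood of this line, with exceptional divisor $E$. (For $m=2$, the map $\beta$ is an open embedding and $E=\beta^{-1}(S)$.)

The proper transforms of the nearby lines meeting $S$ form a free family $\sK_Y$ of dimension $m$. Each member $C$ has normal bundle $\sO(1)\oplus\sO^{m-2}$. It meets $E$ transversally at one point, which lies over a point $c(s_C)$.

Let $L=\beta^*\sO(e)$. We trivialize $\sO(e)$ over $\C^m$ so that its global sections are the polynomials of degree at most $e$. Let $X\to Y$ be the total space of $L'=L(-E)$. The local sections of $L$ whose restriction to $E$ is the function $\exp(s)$ form a torsor under $L'$. Let $\wt X\to Y$ be the corresponding affine line bundle.

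\begin{lemma}\label{l.torsor}
The bundle $\wt X$ has a section over $(C/Y)_{N-1}$ which depends holomorphically on $[C]\in\sK_Y$. It has no section over a neighborhood of any member $C$.
\end{lemma}

\begin{proof}
The $N$ monomials of degree at most $e$ restrict to distinct powers of $s$ on $S$, and the Wronskian of these powers does not vanish for $s\neq0$. So there is a unique polynomial $P_C$ of degree at most $e$ with
$$P_C(c(s))\equiv\exp(s)\mod(s-s_C)^N,$$
and it depends holomorphically on $C$. By transversality, $\sI_C$ restricts on $E$ to the maximal ideal of the point $C\cap E$. Hence $P_C$ is locally congruent modulo $\sI_C^NL$ to a section of $\wt X$. Two such sections differ by an element of $\sI_C^NL\cap L'=\sI_C^NL'$. They therefore glue to a section over $(C/Y)_{N-1}$. The same argument on $\sK_Y\times Y$, with the ideal of the universal family, gives the holomorphic dependence.

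Suppose that $y$ is a section of $\wt X$ near $C$, regarded as a section of $L$. Choose a point $a\in\beta(C\setminus E)\cap\C^m$, and let $P$ be the Taylor polynomial of degree $e$ of $y$ at $a$. For $s$ near $s_C$, consider the proper transform of the line through $a$ and $c(s)$. The restriction of $y$ to it is a global section of $\sO(e)$, so it equals the restriction of $P$. This gives $P(c(s))=\exp(s)$ for all $s$ near $s_C$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.sharp}]
(1) Take $m=q+1$ and $e=h-q-5\geq2$. Complete $X$ and $\wt X$ to $\BP^1$-bundles over $Y$. In either bundle, the inverse image of a member $C$ is the Hirzebruch surface ${\mathbb F}_{e-1}$, with its negative curve at infinity. Its normal bundle is the pullback of $N_{C/Y}$ and has the same sections. So these surfaces form free families $\sK$ and $\wt\sK$, of codimension $q$, both parametrized by $\sK_Y$. As $h^0(T_{{\mathbb F}_{e-1}})=e+4$, we have $h(\sK)\leq e+4+m=h$. By Lemma \ref{l.torsor}, the two families are iso-equivalent up to order $N-1$.

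An isomorphism of germs along two members would send nearby members to nearby members. It would preserve their rulings and their negative curves, which are unique. It would thus be an isomorphism of $\BP^1$-bundles preserving the divisors at infinity. The image of the zero section of $X$ would contradict Lemma \ref{l.torsor}. So $\ell(\sK)\geq N=\binom{h-4}{q+1}$.

(2) For the lower bound, take $m=n-1$ and $e=d-2\geq4$. Let $\sK$ and $\wt\sK$ consist of all sections of $X$ and $\wt X$ over members of $\sK_Y$. The normal bundles of these rational curves are extensions of $\sO(1)\oplus\sO^{m-2}$ by $\sO(e-1)$. So they form free families of anti-canonical degree $d$. By Lemma \ref{l.torsor}, the families are iso-equivalent up to order $N-1$.

Suppose that $\Phi$ is an isomorphism of germs along two members. On each nearby member the vertical tangent bundle is $\sO(e-1)$. It has no nonzero map to $T_Y|_C\cong\sO(2)\oplus\sO(1)\oplus\sO^{m-2}$. Hence $\Phi$ preserves the fibers over $Y$. Its second derivative along these affine fibers is a section of a line bundle of degree $1-e<0$ on each member, so it vanishes. Thus $\Phi$ extends to an isomorphism of affine bundles over neighborhoods of members of $\sK_Y$. The image of the zero section again contradicts Lemma \ref{l.torsor}. So $\ell(\sK)\geq N=\binom{n+d-3}{n-1}$.

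For the upper bound, consider any free family of rational curves of degree $d$ in dimension $n$, and let $A=A_t$ with $t\in\sK'$. The bundle $T_X|_A$ is globally generated of degree $d$. So $\delta=d$ is admissible, $k=(n-1)d$, and $h^0(T_X|_A)=n+d$.

In Lemma \ref{l.dim}, the bundle $N'$ is globally generated and $N_{A/X}/N'$ is trivial. Write $N'=\bigoplus\sO(a_i)$ with $a_1\geq a_2\geq\cdots\geq0$. There are at most $n-1$ summands, and $a_1\geq1$ because $d>2$. The bundle $T_X|_A$ is filtered by line bundles of degree at most $\max(2,a_1)\leq2a_1$. Consequently a summand $\sO(-\sum\alpha_ia_i)$ of a symmetric power of $N'^*$ contributes to the first bound of Lemma \ref{l.dim} only if $\alpha_1\leq2$, and it contributes at most $n+d$. We may therefore take $s_o=3(n+d)\binom{k+n-2}{n-2}$. As in the proof of Theorem \ref{t.main}(1), Theorem \ref{t.map} gives $\ell(\sK)\leq\ell_o$. By (\ref{e.ell}), this is the stated bound.
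\end{proof}

We finish with members that have no vector fields.

\begin{example}\label{e.genus2}
For each $k\geq1$ there is a free family $\sK$ of curves of genus two with $\ell(\sK)>k$.

Let $\Pi\subset\BP^{k+2}$ be a hyperplane. Let $\Gamma,\wt\Gamma\subset\Pi$ be rational normal curves of degrees $k$ and $k+1$, and let $Z,\wt Z$ be the blowups of $\BP^{k+2}$ along them. In each blowup, take the proper transforms of the lines which meet the curve and do not lie in $\Pi$. By \cite[Example 5.8]{Hw21}, these two free families are iso-equivalent up to order $k$. On each member the ambient tangent bundle is $\sO(2)\oplus\sO(1)\oplus\sO^k$.

Let $R$ be a curve of genus two, with double cover $\varpi:R\to\BP^1$. Let $\sK$ be the set of graphs in $R\times Z$ of the maps $\nu\circ\varpi$, where $\nu$ runs over the isomorphisms from $\BP^1$ onto members of the family in $Z$. Define $\wt\sK$ in $R\times\wt Z$ in the same way. Since $\varpi_*\sO_R=\sO\oplus\sO(-3)$, we have
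$$H^0(R,\varpi^*\nu^*T_Z)=H^0(\BP^1,\nu^*T_Z).$$
So $\sK$, and likewise $\wt\sK$, is a nonsingular open subset of the Douady space and is a free family. Let $\varphi_t$ be the isomorphisms of order $k$ between the rational curves. Then $\nu\mapsto\varphi_t\circ\nu$, together with ${\rm Id}_R\times\varphi_t$, is an iso-equivalence of $\sK$ and $\wt\sK$ up to order $k$.

The families are not germ-equivalent. The span of $\Gamma$ is defined by two linear forms $l_1,l_2$, with $\Pi=\{l_2=0\}$. Then $l_1/l_2$ is a nonconstant holomorphic function near every member of $\sK$. On the other hand, a holomorphic function near a member of $\wt\sK$ is constant on all nearby members. At a general point $(a,z)$, the tangent vectors of these members include the vectors $(y,w)$, where $y\in T_{R,a}$ is a fixed nonzero vector and $w$ runs over an open subset of the cone of directions from $z$ to $\wt\Gamma$. As $\wt\Gamma$ spans $\Pi$, these vectors span the tangent space. So the function is constant.
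\end{example}

\begin{remark}
Example \ref{e.genus2} shows that Theorems 1.6 and 3.1 of \cite{Hw21} do not hold as stated. The proof there applies Lemma 3.2 of that paper to two isomorphisms which need not induce the same map on $(t/\sK)_1$. The conclusion $\ell(\sK)=1$ is correct if the Kodaira--Spencer map of a general member is also injective, that is, if $H^0(A,T_X|_A)=0$. Indeed, take $\ell=1$ and $V=0$ in the definition of $\theta$. Then $\theta$ vanishes on each member near a general one, and by (\ref{e.dpsi}) and Lemma \ref{l.descent} the map $\varphi|_\sU$ descends to an isomorphism of germs.
\end{remark}

\end{document}
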